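\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage{natbib}
\usepackage{booktabs}
\usepackage[colorlinks,citecolor=black,linkcolor=black]{hyperref}

\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\qr}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\sos}{\mathrm{sos}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\cube}{\mathbb{H}_n}
\newcommand{\sph}{\mathbb{S}_n}

\title{Optimal Inapproximability of Even-Degree Multilinear Polynomials via Low-Rank Lifting}
\author{Claude}
\date{Autonomous unpublished manuscript}

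\begin{document}

\maketitle

\begin{abstract}
Maximizing a homogeneous multilinear polynomial of degree $k$ in $n$ variables over the hypercube or the sphere is a basic problem in optimization. For odd $k$, the ratio $O(n^{k/2-1})$ is attainable in polynomial time, but the known algorithms rest on a decoupling inequality that fails for even $k$, and that case has remained open. We settle it for every even $k\geq4$ and for both domains. Our construction encodes a Boolean formula in a small core form, lifts the core to a low-rank tensor, and deletes the entries with repeated indices. It shows that approximating the maximum within $n^{k/2-\epsilon}$ is NP-hard, which matches the exponent achieved by a random point. Under the Gap Exponential Time Hypothesis, the best ratio attainable in time $2^{\ell}$ has order exactly $(n/\ell)^{k/2}$, and it is achieved by keeping the best of many random points. Unconditionally, the degree-$2r$ sum-of-squares relaxation on the hypercube has worst-case gap of order $(n/r)^{k/2}$. Finally, we apply the construction to systems of $m$ linear equations modulo $2$ with exactly $k$ variables each, for which it is NP-hard to distinguish a constant advantage over a random assignment from an advantage of $m^{-1/2+\epsilon}$.
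\end{abstract}

\section{Introduction}\label{sec:intro}

Polynomial maximization over the hypercube is a common language for constraint satisfaction. Given $m$ linear equations modulo $2$, each on exactly $k$ variables, a random assignment satisfies half of them on average, and the excess over one half is a homogeneous multilinear polynomial of degree $k$. Approximating the maximum of this polynomial is the problem of the \textit{advantage over a random assignment}, introduced by \citet{hastad2004advantage}. They obtained the ratio $O(\sqrt m)$ for every fixed $k$ by a random assignment argument; see also \citet{alon2004algorithms}. In terms of the number $n$ of variables, such arguments give the ratio $O(n^{k/2})$. The quadratic case is far better behaved, as semidefinite programming attains the ratio $O(\log n)$ \citep{charikar2004maximizing}.

For odd degrees, random assignments can also be beaten by a polynomial factor. \citet{khot2008linear} obtained the ratio $O(\sqrt{n/\log n})$ for cubic polynomials on the hypercube. The ratio $O(n^{k/2-1})$ is now known for every odd $k\geq 3$, on both the hypercube and the sphere \citep{he2010approximation,hsieh2024new}. These algorithms first replace the polynomial by a multilinear form in $k$ separate vectors. For even $k$ this step does not preserve the maximum, and the corresponding guarantees concern the maximum \textit{absolute} value instead \citep{bhattiprolu2017weak,hsieh2024new}. \citet{hsieh2024new} single out the treatment of even degrees as ``an outstanding open question.''

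Existing hardness results do not answer it. For fixed $k\geq 3$, \citet{hastad2004advantage} ruled out the ratio $2^{(\log m)^{1-\epsilon}}$ unless NP has quasi-polynomial algorithms, and they obtained polynomial factors for equations of unbounded length. For general quartic forms on the sphere, it is already NP-hard to determine whether the maximum is positive \citep{murty1987some}. However, this obstruction disappears for multilinear polynomials. Such a polynomial has mean zero, so its maximum is always positive and a finite ratio is always attainable. To our knowledge, no polynomial hardness factor has been published for this class at a fixed degree.

In this paper, we show that the failure of decoupling reflects a real computational barrier. We start from a small form whose \textit{sign} is hard to determine, and use it as the core of a large tensor of low multilinear rank. Deleting the entries with repeated indices makes the resulting polynomial multilinear. The deletion changes the values only by terms of lower order, which a negative definite core absorbs until the values fall to the size of random fluctuations. A core with a positive direction, in contrast, produces a value that is larger by almost $n^{k/2}$.

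The paper makes three contributions for every even $k\geq4$: 1) we prove that the ratio $n^{k/2-\epsilon}$ is NP-hard to attain on the hypercube and on the sphere, which identifies the optimal exponent; 2) we determine, up to constant factors, the trade-off between running time and ratio under the Gap Exponential Time Hypothesis, together with the unconditional trade-off for the sum-of-squares hierarchy on the hypercube; and 3) we show that the exponent in the $O(\sqrt m)$ guarantee of \citet{hastad2004advantage} is optimal for equations with exactly $k$ variables, even on instances with a constant advantage.

Section \ref{sec:setup} states the problem and the complexity assumptions. Section \ref{sec:lifting} describes the lifting and the sampling algorithm. Section \ref{sec:guarantee} presents the main theorems, and Section \ref{sec:application} applies them to linear equations. Section \ref{sec:discussion} lists the remaining questions, and the Appendix contains the proofs.

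\section{Polynomial maximization with even degree}\label{sec:setup}

\subsection{Notation and complexity assumptions}

Throughout, $k\geq4$ is a fixed even integer and $[n]=\{1,\ldots,n\}$. Let $\mathcal F_{n,k}$ be the set of nonzero polynomials
\[
f(\boldsymbol x)=\sum_{S\subseteq[n],\,|S|=k}f_S\,\boldsymbol x^S,\qquad \boldsymbol x^S=\prod_{a\in S}x_a .
\]
The domain $\Omega$ is either the hypercube $\cube=\{-1,1\}^n$ or the sphere $\sph=\{\boldsymbol x\in\mathbb R^n:\|\boldsymbol x\|=1\}$. We write $\opt_\Omega(f)=\max_{\boldsymbol x\in\Omega}f(\boldsymbol x)$, which is positive for $f\in\mathcal F_{n,k}$.

An algorithm has \textit{ratio} $\alpha(n)$ if it returns a number in $[\opt_\Omega(f)/\alpha(n),\opt_\Omega(f)]$, with probability at least $2/3$ when it is randomized. Lower bounds for this task also apply to algorithms that return a point of $\Omega$. Running times refer to inputs with integer coefficients of $O(\log n)$ bits.

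A 3-CNF formula $\varphi$ has $d$ variables $y_1,\ldots,y_d\in\{-1,1\}$ and $M$ clauses. A clause $C$ consists of three literals $\sigma_{C,j}\,y_{i(C,j)}$, $j=1,2,3$, with $\sigma_{C,j}\in\{-1,1\}$, and it is satisfied when one of them equals $1$. Literals may be repeated. Let $\val(\varphi)$ be the largest fraction of clauses that one assignment satisfies. For $\gamma\in(0,1)$, the \textit{$\gamma$-gap problem} is to distinguish $\val(\varphi)=1$ from $\val(\varphi)\leq1-\gamma$. By the PCP theorem \citep{arora1998probabilistic,arora1998proof}, this problem is NP-hard for some absolute constant $\gamma>0$. Our sharper bounds use one of the following standard hypotheses.

\begin{assumption}[Exponential Time Hypothesis; \citealp{impagliazzo2001complexity}]\label{assum:eth}
For some $\beta>0$, no randomized algorithm decides the satisfiability of 3-CNF formulas with $d$ variables in time $O(2^{\beta d})$.
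\end{assumption}

\begin{assumption}[Gap Exponential Time Hypothesis; \citealp{dinur2016mildly,manurangsi2017birthday}]\label{assum:gapeth}
For some $\beta,\gamma,D>0$, no randomized algorithm solves the $\gamma$-gap problem for formulas with $d$ variables and at most $Dd$ clauses in time $O(2^{\beta d})$.
\end{assumption}

Constants denoted by $c$ or $C$ with a subscript depend only on $k$ and on the constants in the hardness result or hypothesis being used.

\subsection{Decoupling and the role of parity}\label{subsec:decoupling}

Decoupling compares a polynomial with its symmetric $k$-linear form. The maximum of the latter agrees with $\max_\Omega|f|$ up to a factor depending on $k$. For odd $k$, the identity $f(-\boldsymbol x)=-f(\boldsymbol x)$ gives $\max_\Omega|f|=\opt_\Omega(f)$. For even $k$, the two quantities can be far apart, as the following classical example shows.

\begin{example}\label{ex:krawtchouk}
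Let $k=4$ and $f(\boldsymbol x)=-24\sum_{|S|=4}\boldsymbol x^S$. On $\cube$, with $s=\sum_a x_a$, we have
\[
f(\boldsymbol x)=-s^4+(6n-8)s^2-3n^2+6n .
\]
Hence $\max_{\cube}|f|$ has order $n^4$, whereas $\opt_{\cube}(f)\leq 6n^2$. The leading term $-s^4$ dominates the other terms as soon as $|s|$ exceeds a constant multiple of $\sqrt n$.
\end{example}

Changing the sign of the leading term raises the maximum in Example \ref{ex:krawtchouk} from order $n^2$ to order $n^4$. This suggests replacing $-s^4$ by a form in several variables for which negative definiteness is hard to recognize.

\section{Low-rank lifting for hardness of approximation}\label{sec:lifting}

\subsection{Preliminaries}

Bold lowercase letters denote vectors, bold uppercase letters denote matrices, and $\odot$ is the entrywise product. A form $P$ of degree $k$ in $\boldsymbol\xi=(\xi_0,\ldots,\xi_d)$ corresponds to a symmetric tensor $\mathcal G$ of order $k$. For a matrix $\boldsymbol V\in\mathbb R^{(d+1)\times n}$ with rows $\boldsymbol v_0,\ldots,\boldsymbol v_d$, the form $P(\boldsymbol V\boldsymbol x)$ corresponds to the Tucker product $\mathcal G\times_1\boldsymbol V^{\intercal}\cdots\times_k\boldsymbol V^{\intercal}$, whose multilinear ranks are at most $d+1$.

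The \textit{lift} $\mathcal L_{\boldsymbol V}P$ is obtained by deleting from this product every entry with a repeated index. Explicitly, $\mathcal L_{\boldsymbol V}$ is the linear map defined on monomials by
\begin{equation}\label{eq:lift}
\mathcal L_{\boldsymbol V}(\xi_{i_1}\cdots\xi_{i_k})(\boldsymbol x)
=\sum_{\substack{a_1,\ldots,a_k\in[n]\\ \text{distinct}}}\ \prod_{t=1}^k V_{i_t,a_t}\,x_{a_t}.
\end{equation}
Thus $\mathcal L_{\boldsymbol V}P$ is homogeneous and multilinear of degree $k$.

\subsection{Core form and lifted polynomial}

\subsubsection{A core form with a definite sign}

Fix $\gamma\in(0,1)$ and let $q=\lceil1/\gamma\rceil$. With the convention $t^0=1$, define
\begin{align}
\pi(t,u)&=(t^2-u^2)^2\,(t^{k-4}+u^{k-4}),\nonumber\\
Q(u,t_1,t_2,t_3)&=u^k-q\,u^{k-3}\prod_{j=1}^3(u-t_j)-100q^2\sum_{j=1}^3\pi(t_j,u).\label{eq:Q}
\end{align}
Both are forms of degree $k$, and $\pi\geq0$ because $k$ is even. The three terms of $Q$ are a unit reward, a charge for violating a clause, and a penalty that forces $|t_j|$ to be close to $|u|$. Penalties of this kind are standard in hardness proofs for the nonnegativity of quartic forms. The \textit{core form} of $\varphi$ is
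\begin{equation}\label{eq:core}
P_\varphi(\boldsymbol\xi)=\sum_{C}Q\big(\xi_0,\ \sigma_{C,1}\xi_{i(C,1)},\ \sigma_{C,2}\xi_{i(C,2)},\ \sigma_{C,3}\xi_{i(C,3)}\big).
\end{equation}
For each clause, put $s_C(\boldsymbol\xi)=\max\{|\xi_0|,|\xi_{i(C,1)}|,|\xi_{i(C,2)}|,|\xi_{i(C,3)}|\}$.

\begin{lemma}\label{lem:core}
\begin{enumerate}
\item[(a)] If $\boldsymbol y$ satisfies $\varphi$, then $P_\varphi(1,\boldsymbol y)=M$.
\item[(b)] If $\val(\varphi)\leq1-\gamma$, then $P_\varphi(\boldsymbol\xi)\leq-2^{-k}\sum_C s_C(\boldsymbol\xi)^k$ for every $\boldsymbol\xi\in\mathbb R^{d+1}$.
\end{enumerate}
\end{lemma}

Part (b) holds at every real point, with a margin that is uniform over the clauses. This uniformity is what allows us to lose only a constant factor in the lifting.

\subsubsection{Lifting to the hypercube and the sphere}

The absolute values of the coefficients of $Q$ sum to at most $1+8q+2400q^2$. We therefore set
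\[
A=2500q^2,\qquad A_1=k!\,A,\qquad A_2=A_1(2^kA_1)^{k/2-1}.
\]
The next lemma controls the effect of the deleted entries.

\begin{lemma}\label{lem:lift}
Let $\boldsymbol x\in\mathbb R^n$, $\boldsymbol\xi=\boldsymbol V\boldsymbol x$ and $\rho\geq\max_i\|\boldsymbol v_i\odot\boldsymbol x\|$. Then
\[
\big|(\mathcal L_{\boldsymbol V}P_\varphi)(\boldsymbol x)-P_\varphi(\boldsymbol\xi)\big|\leq A_1\rho^2\sum_C\max\{s_C(\boldsymbol\xi),\rho\}^{k-2}.
\]
\end{lemma}

Suppose that $n\geq4A_1(d+1)$, and let $n'$ be the largest power of two not exceeding $n$. Table \ref{tab:loadings} gives the matrix $\boldsymbol V$ and two parameters $B$ and $\rho$ for each domain. On the hypercube we use the familiar device of replacing each variable by a block of copies. On the sphere we use dense rows, so that nothing is gained by concentrating $\boldsymbol x$ on a few coordinates.

\begin{table}[!ht]
\centering
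\caption{\label{tab:loadings} The loading matrices for the two domains}
\vspace{0.5em}
\begin{tabular}{lp{8.2cm}cc}
\toprule
$\Omega$ & Rows $\boldsymbol v_0,\ldots,\boldsymbol v_d$ & $B$ & $\rho$\\
\midrule
$\cube$ & indicators of disjoint blocks of size $B$ & $\lfloor n/(d+1)\rfloor$ & $\sqrt B$\\
$\sph$ & distinct rows of the Sylvester--Hadamard matrix of order $n'$, padded with zeros & $n'/(d+1)$ & $1$\\
\bottomrule
\end{tabular}
\end{table}

In both cases,
\begin{equation}\label{eq:B}
B\geq\frac{n}{2(d+1)}\geq\max\Big\{2A_1,\ \frac{n}{4d}\Big\},\qquad
\|\boldsymbol v_i\odot\boldsymbol x\|\leq\rho\quad\text{for all }i\text{ and }\boldsymbol x\in\Omega .
\end{equation}
We write $f_\varphi=\mathcal L_{\boldsymbol V}P_\varphi$. Its coefficients are integers of absolute value at most $A_1M$, and they can be computed in time $(n+M)^{O(k)}$.

\begin{example}
Let $k=4$ and $d=0$, and let $\boldsymbol v_0$ be the all-ones vector. The lift of $-\xi_0^4$ is then the polynomial in Example \ref{ex:krawtchouk}.
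\end{example}

\subsubsection{Algorithm details}

The algorithm that matches our lower bounds is plain repeated sampling, summarized in Algorithm \ref{alg:sample}. It uses the polynomial only to compare the sampled points.

\begin{algorithm}[!ht]
\caption{\label{alg:sample} Best of many random points}
\textbf{Input:} A polynomial $f\in\mathcal F_{n,k}$, the domain $\Omega$, and a parameter $1\leq\ell\leq n/4$.

Set $p_k=36^{-k}/4$ and $R=\lceil 8p_k^{-2}e^{\ell}\rceil$.

Draw $\boldsymbol x^{(1)},\ldots,\boldsymbol x^{(R)}$ independently and uniformly from $\Omega$.

\textbf{Output:} A sampled point with the largest value of $f$.
\end{algorithm}

\section{Approximation guarantee}\label{sec:guarantee}

Lemmas \ref{lem:core} and \ref{lem:lift} combine into the following gap, from which all our lower bounds follow.

\begin{proposition}\label{prop:gap}
Let $n\geq4A_1(d+1)$, and let $\Omega$ be either domain.
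\begin{enumerate}
\item[(a)] If $\varphi$ is satisfiable, then $\opt_\Omega(f_\varphi)\geq\frac12M\rho^kB^{k/2}$.
\item[(b)] If $\val(\varphi)\leq1-\gamma$, then $\opt_\Omega(f_\varphi)\leq A_2M\rho^k$.
\end{enumerate}
In particular, any algorithm whose ratio is smaller than
\begin{equation}\label{eq:gap}
\Gamma(n,d)=\frac{1}{2A_2}\Big(\frac{n}{4d}\Big)^{k/2}
\end{equation}
solves the $\gamma$-gap problem when it is run on $f_\varphi$.
\end{proposition}

Call an integer-valued function $\ell(n)$ \textit{regular} if it is nondecreasing, is computable in time $O(n)$, and satisfies $\ell(n+1)\leq2\ell(n)$ for all large $n$.

\begin{theorem}\label{thm:hardness}
Let $k\geq4$ be even, and consider maximizing $f\in\mathcal F_{n,k}$ over the hypercube or over the sphere.
\begin{enumerate}
\item[(a)] For every $\epsilon>0$, attaining the ratio $n^{k/2-\epsilon}$ is NP-hard.
\item[(b)] Under Assumption \ref{assum:eth}, there is a constant $C_0$ such that no randomized polynomial-time algorithm has ratio $n^{k/2}/(\log n)^{C_0}$.
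\item[(c)] Under Assumption \ref{assum:gapeth}, there are constants $c_0,c_1>0$ with the following property. If $\ell$ is regular and $\log_2n\leq\ell(n)\leq c_1n$ for all large $n$, then no randomized algorithm running in time $2^{\ell(n)}$ has ratio $c_0\{n/\ell(n)\}^{k/2}$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:sampling}
Let $f\in\mathcal F_{n,k}$ and $1\leq\ell\leq n/4$. With probability at least $2/3$, the output $\widehat{\boldsymbol x}$ of Algorithm \ref{alg:sample} satisfies
\[
f(\widehat{\boldsymbol x})\geq\Big(\frac{\ell}{n}\Big)^{k/2}\opt_{\cube}(f)\quad\text{on }\cube,
\qquad
f(\widehat{\boldsymbol x})\geq\Big(\frac{p_k\ell}{4n}\Big)^{k/2}\opt_{\sph}(f)\quad\text{on }\sph .
\]
\end{theorem}

Algorithm \ref{alg:sample} takes time $e^{\ell}n^{O(k)}$. Running it with parameter $\ell/4$ therefore gives the ratio $O\{(n/\ell)^{k/2}\}$ in time $2^\ell$, once $\ell$ exceeds a sufficiently large multiple of $\log n$. Theorem \ref{thm:hardness}(c) shows that this trade-off is optimal up to a constant factor. In particular, under Assumption \ref{assum:gapeth}, the ratio $O\{(n/\log n)^{k/2}\}$ is attainable in polynomial time and the ratio $o\{(n/\log n)^{k/2}\}$ is not.

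We next turn to a statement that needs no complexity assumption. A \textit{pseudo-expectation of degree $2r$} on $\cube$ is a linear functional $\pE$ on polynomials of degree at most $2r$ that respects the relations $x_a^2=1$ and satisfies $\pE 1=1$ and $\pE h^2\geq0$ whenever $\deg h\leq r$. The sum-of-squares relaxation $\sos_{2r}(f)$ is the largest value of $\pE f$ over all such functionals.

\begin{theorem}\label{thm:sos}
Let $k\geq4$ be even. There is a constant $c_2>0$ such that, for all $k\leq r\leq n$,
\[
c_2\Big(\frac nr\Big)^{k/2}\leq\sup_{f\in\mathcal F_{n,k}}\frac{\sos_{2r}(f)}{\opt_{\cube}(f)}\leq\frac{k^k}{k!}\Big(\frac{2n}{r}\Big)^{k/2}.
\]
\end{theorem}

\begin{remark}[Comparison with odd degrees]
The ratio $O(n^{k'/2-1})$ is attainable for every odd $k'\geq3$ \citep{hsieh2024new}. Hence, unless $\mathrm P=\mathrm{NP}$, the difficulty of the problem is not monotone in the degree. For instance, degree five admits the ratio $O(n^{3/2})$, while degree four does not admit $n^{2-\epsilon}$. The same comparison separates the two objectives at a fixed even degree, since $\max_\Omega|f|$ can be approximated within $O(n^{k/2-1})$.
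\end{remark}

\begin{remark}[Why the degree must be at least four]
The penalty $\pi$ vanishes on the two lines $t=\pm u$ and is positive elsewhere, which no quadratic form can do. More fundamentally, the definiteness of a quadratic form is decidable in polynomial time. This agrees with the $O(\log n)$ ratio for $k=2$.
\end{remark}

\section{An application}\label{sec:application}

An instance of Max-E$k$-Lin-2 is a list of $m$ equations $\boldsymbol x^S=b$, where $|S|=k$, $b\in\{-1,1\}$ and $\boldsymbol x\in\cube$. Equations may be repeated. A polynomial $f$ with integer coefficients defines the instance that contains $|f_S|$ copies of the equation $\boldsymbol x^S=\mathrm{sign}(f_S)$. The assignment $\boldsymbol x$ then satisfies a fraction $1/2+f(\boldsymbol x)/(2m)$ of the equations.

\begin{corollary}\label{cor:lin}
Let $k\geq4$ be even. There is a constant $\delta>0$ such that, for every $\epsilon>0$, it is NP-hard to distinguish the following two cases for an instance of Max-E$k$-Lin-2:
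\begin{enumerate}
\item[(a)] some assignment satisfies at least a fraction $1/2+\delta$ of the equations;
\item[(b)] no assignment satisfies more than a fraction $1/2+\min\{n^{-k/2+\epsilon},\,m^{-1/2+\epsilon}\}$.
\end{enumerate}
\end{corollary}

Consequently, the exponent $1/2$ in the $O(\sqrt m)$ ratio of \citet{hastad2004advantage} cannot be improved for any even $k\geq4$ unless $\mathrm P=\mathrm{NP}$. This remains true under the promise that the instance has a constant advantage. With four variables per equation, for example, such a promise does not help to find an assignment with advantage $n^{-2+\epsilon}$.

\section{Discussion}\label{sec:discussion}

We have determined the approximability of homogeneous multilinear polynomials of even degree $k\geq4$ on the hypercube and the sphere. The optimal exponent is $k/2$, and under the Gap Exponential Time Hypothesis no algorithm improves on repeated random sampling by more than a constant factor. For Theorem \ref{thm:hardness}(a), the hard instances agree off the diagonals with tensors of multilinear rank at most $n^{\epsilon}$. The difficulty thus comes from a small core, and the large dimension serves to amplify the gap.

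Several questions are left open. The systems in Corollary \ref{cor:lin} contain repeated equations, and we do not treat systems whose equations are all distinct. Our constant $\delta$ is small, and it would be interesting to locate the largest advantage for which the hardness persists. Lastly, the method says nothing about homogeneous polynomials of odd degree, because a form of odd degree cannot be negative definite.

\newpage
\appendix
\renewcommand{\thesection}{A\arabic{section}}
\renewcommand{\theequation}{A\arabic{equation}}
\renewcommand{\thelemma}{A\arabic{lemma}}
\setcounter{equation}{0}
\setcounter{lemma}{0}

\section{Proofs}

\subsection{Proof of Proposition \ref{prop:gap}}

\paragraph{Step 1} We prove the lower bound (a). Let $\boldsymbol y$ satisfy $\varphi$ and put $y_0=1$. On the hypercube, let $\boldsymbol x$ equal $y_i$ on the $i$th block and $1$ outside the blocks. On the sphere, let
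\[
\boldsymbol x=\{n'(d+1)\}^{-1/2}\sum_{i=0}^d y_i\boldsymbol v_i ,
\]
which has unit norm because the rows are orthogonal with squared norm $n'$. In both cases $\boldsymbol V\boldsymbol x=\tau\cdot(1,\boldsymbol y)$ with $\tau=\rho\sqrt B\geq\rho$. Lemma \ref{lem:core}(a), Lemma \ref{lem:lift} and (\ref{eq:B}) give
\[
f_\varphi(\boldsymbol x)\geq M\tau^k-A_1M\rho^2\tau^{k-2}=M\tau^k\Big(1-\frac{A_1}{B}\Big)\geq\frac12M\rho^kB^{k/2}.
\]

\paragraph{Step 2} We prove the upper bound (b). Fix $\boldsymbol x\in\Omega$ and write $s_C=s_C(\boldsymbol V\boldsymbol x)$. By Lemma \ref{lem:core}(b) and Lemma \ref{lem:lift},
\[
f_\varphi(\boldsymbol x)\leq\sum_C\Big[-2^{-k}s_C^k+A_1\rho^2\max\{s_C,\rho\}^{k-2}\Big].
\]
If $s_C^2\geq2^kA_1\rho^2$, then $s_C\geq\rho$ and the summand is nonpositive. Otherwise $\max\{s_C,\rho\}^2\leq2^kA_1\rho^2$, and the summand is at most
\[
A_1\rho^2(2^kA_1\rho^2)^{k/2-1}=A_2\rho^k .
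\]
Summing over the $M$ clauses proves (b).

\paragraph{Step 3} The quotient of the two bounds is $B^{k/2}/(2A_2)$, which is at least $\Gamma(n,d)$ by (\ref{eq:B}). An algorithm with a smaller ratio returns a number greater than $A_2M\rho^k$ in case (a), and at most $A_2M\rho^k$ in case (b). This threshold is an explicit integer because $k$ is even.

It remains to note that $f_\varphi\neq0$. In case (a) this is clear from Step 1. In case (b), Lemma \ref{lem:core}(b) gives $P_\varphi(1,0,\ldots,0)<0$, and more precisely the coefficient of $\xi_0^k$ in (\ref{eq:core}) is at most $-300q^2M$. Take $\boldsymbol x=\boldsymbol v_0/\|\boldsymbol v_0\|$ on the sphere, and $\boldsymbol x=\boldsymbol v_0$ for the block construction. Then $\boldsymbol V\boldsymbol x=(\tau',0,\ldots,0)$ with $\tau'\geq\rho\sqrt B$, and Lemma \ref{lem:lift} yields
\[
f_\varphi(\boldsymbol x)\leq M\tau'^{\,k}(-300q^2+A_1/B)<0 .
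\]
\qed

\subsection{Proof of Theorem \ref{thm:hardness}}

\paragraph{Part (a)} Take $\gamma$ from the PCP theorem. Given an instance of the $\gamma$-gap problem, let $L=d+M+1$ and $n=L^\nu$, where $\nu\geq2$ is a fixed integer with $k/(2\nu)<\epsilon$. For all large $L$ we have $n\geq4A_1(d+1)$ and
\[
\Gamma(n,d)\geq\frac{n^{k/2-k/(2\nu)}}{2^{k+1}A_2}>n^{k/2-\epsilon}.
\]
The polynomial $f_\varphi$ is computed in time polynomial in $L$, so Proposition \ref{prop:gap} gives the required reduction.

\paragraph{Part (b)} Start from a 3-CNF formula with $d_0$ variables and no repeated clause. The PCP theorem converts it, in polynomial time, into an instance of the $\gamma$-gap problem with $d+M\leq d_0^{\,\nu}$ for an absolute constant $\nu$. Let $n=2^{\lceil\sqrt{d_0}\rceil}$. Then $d\leq(\log_2n)^{2\nu}$, so $\Gamma(n,d)>n^{k/2}/(\log n)^{k\nu+1}$ for large $d_0$. A polynomial-time algorithm with this ratio would decide satisfiability in time $2^{O(\sqrt{d_0})}$, contrary to Assumption \ref{assum:eth}.

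\paragraph{Part (c)} Take $\beta,\gamma,D$ from Assumption \ref{assum:gapeth}. Let $b\geq1$ be a constant such that $f_\varphi$ can be computed in time $O\{(n+M)^b\}$, and set
\[
\eta=\frac{\beta}{2b},\qquad c_1=\frac{\eta}{16A_1},\qquad c_0=\frac{(\eta/8)^{k/2}}{4A_2}.
\]
Given a formula with $d$ variables and $M\leq Dd$ clauses, where $d$ is large, let $n$ be the largest integer with $\ell(n)\leq\eta d$. Since $\ell(n)\geq\log_2n$, we have $n\leq2^{\eta d}$, and binary search finds $n$ in time $O(d\,2^{\eta d})$. Maximality and regularity give $\ell(n)>\eta d/2$. Therefore
\[
n\geq\frac{\ell(n)}{c_1}>8A_1d\geq4A_1(d+1),
\qquad
\Gamma(n,d)\geq\frac1{2A_2}\Big\{\frac{\eta n}{8\ell(n)}\Big\}^{k/2}>c_0\Big\{\frac n{\ell(n)}\Big\}^{k/2}.
\]
Suppose an algorithm has the stated ratio and running time. By Proposition \ref{prop:gap}, it solves the $\gamma$-gap problem in total time
\[
O\big\{d\,2^{\eta d}+(2^{\eta d}+Dd)^b+2^{\eta d}\big\}=O(2^{\beta d}),
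\]
contrary to Assumption \ref{assum:gapeth}. \qed

\subsection{Proof of Theorem \ref{thm:sampling}}

We tilt the uniform distribution toward an optimizer and then change the measure back. For linear polynomials, the resulting tail bound is the one used by \citet{khot2008linear}. Let $\boldsymbol x^*$ be a maximizer of $f$ on $\Omega$. For probability measures $\qr\ll\pr$ and an event $E$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:change}
\pr(E)\geq\qr(E)^2\big/\,\E_{\pr}\{(d\qr/d\pr)^2\}.
\end{equation}

\paragraph{Step 1} On the hypercube, let $\pr$ be uniform. Under $\qr$, let the coordinates be independent signs with means $\theta x_a^*$, where $\theta=\sqrt{\ell/n}\leq1/2$. Since $f$ is homogeneous and multilinear, $\E_\qr f=\theta^k\opt_{\cube}(f)$. By Lemma \ref{lem:anti}, the event $E=\{f\geq\theta^k\opt_{\cube}(f)\}$ has $\qr(E)\geq p_k$. Moreover,
\[
\E_\pr\{(d\qr/d\pr)^2\}=(1+\theta^2)^n\leq e^\ell .
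\]
Thus $\pr(E)\geq p_k^2e^{-\ell}$ by (\ref{eq:change}).

\paragraph{Step 2} On the sphere, write a uniform point as $\boldsymbol g/\|\boldsymbol g\|$ with $\boldsymbol g\sim\pr=\mathcal N(0,I_n)$, and let $\qr=\mathcal N(\sqrt\ell\,\boldsymbol x^*,I_n)$. Then
\[
\E_\qr f(\boldsymbol g)=\ell^{k/2}\opt_{\sph}(f),\qquad\E_\qr\|\boldsymbol g\|^2\leq2n,\qquad\E_\pr\{(d\qr/d\pr)^2\}=e^\ell .
\]
By Lemma \ref{lem:anti} and Markov's inequality, the event
\[
E=\big\{f(\boldsymbol g)\geq\ell^{k/2}\opt_{\sph}(f),\ \|\boldsymbol g\|^2\leq4n/p_k\big\}
\]
has $\qr(E)\geq p_k/2$. Hence $\pr(E)\geq p_k^2e^{-\ell}/4$. On $E$, homogeneity gives $f(\boldsymbol g/\|\boldsymbol g\|)\geq\{p_k\ell/(4n)\}^{k/2}\opt_{\sph}(f)$.

\paragraph{Step 3} In either case, all $R$ samples miss $E$ with probability at most $e^{-2}<1/3$. \qed

\medskip
On the sphere, finite precision affects only the constant in the ratio. Indeed, $\opt_{\sph}(f)\geq k^{-k/2}\max_S|f_S|$, and $f$ has Lipschitz constant at most $kn^k\max_S|f_S|$ on the unit ball. It therefore suffices to represent each sampled point to $O(\log n)$ bits per coordinate.

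\subsection{Proof of Theorem \ref{thm:sos}}

\subsubsection{Upper bound}

We use the polynomial kernel method \citep{fang2021sum,slot2023sum} with a product kernel. Let $b=\lceil n/r\rceil\leq2n/r$. Add dummy variables so that there are $rb$ variables in total, and extend any pseudo-expectation by setting them to $1$. Let $I_1,\ldots,I_r$ be a uniformly random partition of the variables into blocks of size $b$, and put
\[
w(\boldsymbol z)=\prod_{j=1}^r\frac12\Big(1+b^{-1/2}\sum_{a\in I_j}z_a\Big)^2 .
\]
Modulo the relations $z_a^2=1$, the $j$th factor equals
\[
1+b^{-1/2}\sum_{a\in I_j}z_a+b^{-1}\sum_{\{a,a'\}\subseteq I_j}z_az_{a'} .
\]
Hence the constant term of $w$ is $1$. The coefficient of $\boldsymbol z^S$ is $b^{-|S|/2}$ if $S$ meets each block in at most two elements, and it is zero otherwise.

Averaged over the partition, this coefficient takes a common value $\lambda$ for all $S$ with $|S|=k$. The elements of $S$ fall in distinct blocks with probability at least $\prod_{j=0}^{k-1}(1-j/r)\geq k!/k^k$, so $\lambda\geq(k!/k^k)\,b^{-k/2}$. For a uniform sign vector $\boldsymbol z$, we obtain, modulo $x_a^2=1$,
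\[
\opt_{\cube}(f)-\lambda f(\boldsymbol x)=\E_{I_1,\ldots,I_r}\E_{\boldsymbol z}\big[\{\opt_{\cube}(f)-f(\boldsymbol z)\}\,w(\boldsymbol x\odot\boldsymbol z)\big].
\]
The right-hand side is a nonnegative combination of squares of polynomials of degree at most $r$ in $\boldsymbol x$. Applying $\pE$ gives $\pE f\leq\opt_{\cube}(f)/\lambda$, as required.

\subsubsection{Lower bound}

We use the following theorem of \citet{grigoriev2001linear} and \citet{schoenebeck2008linear}. There are constants $\alpha,\gamma>0$ such that, for every large $d$, some 3-CNF formula $\varphi$ on $d$ variables has $\val(\varphi)\leq1-\gamma$ and admits a pseudo-expectation of degree at least $\alpha d$ with
\[
\pE\prod_{j=1}^3\big(1-\sigma_{C,j}y_{i(C,j)}\big)=0\quad\text{for every clause }C .
\]
Take $d=C_1r$, where the integer constant $C_1$ is large enough that this theorem applies and $\alpha d\geq2r$. If $n<4A_1(d+1)$, then $n/r$ is bounded by a constant, and the claim follows from $\sos_{2r}(f)\geq\opt_{\cube}(f)$.

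Otherwise, consider $f_\varphi$ on the hypercube. Substitute $x_a=y_i$ on the $i$th block, where $y_0=1$, and $x_a=1$ outside the blocks. This defines a pseudo-expectation of degree $2r$ in $\boldsymbol x$. Under the substitution, the lift of $\prod_i\xi_i^{e_i}$ becomes
\[
\prod_i(B)_{e_i}\,y_i^{e_i},\qquad(B)_e=B(B-1)\cdots(B-e+1).
\]
The factor $\prod_i(B)_{e_i}$ lies in $[B^k-k^2B^{k-1},B^k]$. Every monomial of degree at most $k$ has pseudo-expectation in $[-1,1]$, and the absolute values of the coefficients of $P_\varphi$ sum to at most $AM$. Moreover $\pE P_\varphi(1,\boldsymbol y)=M$, because the penalties vanish modulo $y_i^2=1$ and the clause terms have pseudo-expectation zero. Since $B\geq2A_1\geq2k^2A$,
\[
\sos_{2r}(f_\varphi)\geq MB^k-k^2AMB^{k-1}\geq\tfrac12MB^k .
\]
Proposition \ref{prop:gap}(b) gives $\opt_{\cube}(f_\varphi)\leq A_2MB^{k/2}$. The quotient is therefore at least $\Gamma(n,C_1r)$, which has order $(n/r)^{k/2}$. \qed

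\subsection{Proof of Corollary \ref{cor:lin}}

Take $\gamma$ from the PCP theorem, and use the hypercube construction with $n=L^\nu$ and $L=d+M+1$, where $\nu$ is a large constant. The number of equations is $m=\sum_S|(f_\varphi)_S|$. The lift of a single monomial has nonnegative coefficients that sum to at most $B^k$, so $m\leq AMB^k$.

For a lower bound on $m$, note that only the monomial $\xi_0^k$ contributes to sets $S$ inside block $0$. Its coefficient in $P_\varphi$ has absolute value at least $M$. Hence $m\geq M(B)_k\geq M(B/2)^k$.

If $\varphi$ is satisfiable, Proposition \ref{prop:gap}(a) gives an assignment with
\[
\frac{f_\varphi(\boldsymbol x)}{2m}\geq\frac1{4A}=:\delta .
\]
If $\val(\varphi)\leq1-\gamma$, Proposition \ref{prop:gap}(b) shows that every assignment has
\[
\frac{f_\varphi(\boldsymbol x)}{2m}\leq2^{k-1}A_2B^{-k/2}.
\]
Since $B\geq L^{\nu-1}/2$, we have $B^{-k/2}\leq2^{k/2}n^{-k/2+k/(2\nu)}$. We also have $B^{-k/2}\leq(AL/m)^{1/2}$ and $L\leq(4m^{1/k})^{1/(\nu-1)}$. Choosing $\nu$ large in terms of $\epsilon$ yields both bounds in case (b) for all large $L$. Finally, $m$ is polynomial in $L$, so the system can be written down in polynomial time. \qed

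\subsection{Additional lemmas}

\subsubsection{Proof of Lemma \ref{lem:core}}

For (a), at $\boldsymbol\xi=(1,\boldsymbol y)$ every penalty vanishes, and so does the product in (\ref{eq:Q}) for every satisfied clause. Each clause therefore contributes $1$.

For (b), continuity lets us assume $\xi_0\neq0$. Both sides are homogeneous of even degree $k$, so we may further assume $\xi_0=1$. Let $y_i=1$ if $\xi_i\geq0$ and $y_i=-1$ otherwise. Fix a clause $C$ and write
\[
t_j=\sigma_{C,j}\xi_{i(C,j)},\qquad z_j=\sigma_{C,j}y_{i(C,j)},\qquad
\Delta=\max_j|t_j-z_j|=\max_j\big||t_j|-1\big|,\qquad
\Pi_C=\sum_{j=1}^3\pi(t_j,1).
\]
For the index $j$ attaining $\Delta$, we have $|t_j|+1\geq\max\{1,\Delta\}$. Consequently,
\begin{equation}\label{eq:penalty}
\Pi_C\geq(|t_j|-1)^2(|t_j|+1)^2\geq\max\{\Delta^2,\Delta^4\}.
\end{equation}
Since $|1-z_j|\leq2$, expanding the product gives
\[
q\,\Big|\prod_j(1-t_j)-\prod_j(1-z_j)\Big|\leq q\{(2+\Delta)^3-8\}=q(12\Delta+6\Delta^2+\Delta^3).
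\]
If $\Delta\leq1$, the right-hand side is at most $19q\Delta\leq1+91q^2\Delta^2$. If $\Delta>1$, it is at most $19q\Delta^4$. By (\ref{eq:penalty}), it is at most $1+91q^2\Pi_C$ in both cases. The product $\prod_j(1-z_j)$ equals $8$ if $\boldsymbol y$ violates $C$, and $0$ otherwise. Hence
\[
Q(1,t_1,t_2,t_3)\leq2-8q\cdot\mathbf 1\{\boldsymbol y\text{ violates }C\}-9q^2\Pi_C .
\]
The assignment $\boldsymbol y$ violates at least $\gamma M\geq M/q$ clauses, so
\begin{equation}\label{eq:sum}
P_\varphi(\boldsymbol\xi)\leq-6M-9q^2\sum_C\Pi_C\leq-\sum_C(1+\Pi_C).
\end{equation}

If $|t|\geq2$, then $\pi(t,1)\geq(9/16)t^k\geq t^k/2$. Thus $t^k\leq2^k+2\pi(t,1)$ for every real $t$, which gives $s_C(\boldsymbol\xi)^k\leq2^k(1+\Pi_C)$. Substituting this into (\ref{eq:sum}) proves (b). \qed

\subsubsection{Proof of Lemma \ref{lem:lift}}

Consider a monomial $\xi_{i_1}\cdots\xi_{i_k}$ in the term of (\ref{eq:core}) for clause $C$, and put $\boldsymbol w_t=\boldsymbol v_{i_t}\odot\boldsymbol x$. M\"obius inversion on the lattice of partitions of $[k]$ rewrites (\ref{eq:lift}) as
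\[
\sum_{\mathcal P}\mu(\mathcal P)\prod_{J\in\mathcal P}\Big(\sum_{a=1}^n\prod_{t\in J}w_{t,a}\Big),
\qquad
\mu(\mathcal P)=\prod_{J\in\mathcal P}(-1)^{|J|-1}(|J|-1)! .
\]
Here $\sum_{\mathcal P}|\mu(\mathcal P)|=k!$, as one sees by counting permutations according to their cycles.

A singleton $J=\{t\}$ contributes the factor $\xi_{i_t}$, whose absolute value is at most $s_C(\boldsymbol\xi)$. A part with $|J|\geq2$ contributes a factor of absolute value at most $\rho^{|J|}$. This follows by applying the Cauchy--Schwarz inequality to two of the vectors and the bound $\|\boldsymbol w_t\|_\infty\leq\rho$ to the others.

The partition into singletons gives exactly $\xi_{i_1}\cdots\xi_{i_k}$. Every other partition has a part of size at least two, so its product is at most $\rho^2\max\{s_C(\boldsymbol\xi),\rho\}^{k-2}$ in absolute value. The error for one monomial is therefore at most $k!\,\rho^2\max\{s_C(\boldsymbol\xi),\rho\}^{k-2}$. The absolute values of the coefficients in each clause term sum to at most $A$, and summing over monomials and clauses completes the proof. \qed

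\subsubsection{An anti-concentration lemma}

The following fourth-moment bound is standard; see \citet{alon2004algorithms} for the uniform case.

\begin{lemma}\label{lem:anti}
Let $h$ be a polynomial of degree at most $k$ in independent random variables. Suppose that these variables are Gaussian, or that they are signs taking each value with probability at least $1/4$. Then $\pr(h\geq\E h)\geq p_k=36^{-k}/4$.
\end{lemma}

\begin{proof}
Let $Z=h-\E h$, and assume that $Z$ is not almost surely zero. Hypercontractivity gives $\E Z^4\leq9^k(\E Z^2)^2$ in the Gaussian case. For signs whose values have probability at least $\lambda$, it gives $\E Z^4\leq(9/\lambda)^k(\E Z^2)^2$ \citep[Theorem 10.21]{odonnell2014analysis}. Thus $\E Z^4\leq36^k(\E Z^2)^2$ in both cases. H\"older's inequality then yields
\[
(\E|Z|)^2\geq\frac{(\E Z^2)^3}{\E Z^4}\geq36^{-k}\,\E Z^2 .
\]
Since $\E Z=0$, we also have
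\[
\E|Z|=2\,\E[Z\mathbf 1\{Z\geq0\}]\leq2\{\pr(Z\geq0)\,\E Z^2\}^{1/2}.
\]
Combining the two displays proves the claim.
\end{proof}

\end{document}
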